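\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\DeclareMathOperator{\la}{la}
\newcommand{\ve}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\newenvironment{proofc}{\begin{proof}[Proof of Claim]}{\end{proof}}

\begin{document}
\title{Linear arboricity of dense graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that there is an absolute constant $c>0$ for which the Linear Arboricity Conjecture holds for every sufficiently large $n$-vertex graph $G$ with $\Delta(G)\ge n^{1-c}$: the edges of $G$ can be partitioned into $\lceil(\Delta(G)+1)/2\rceil$ linear forests.
\end{abstract}

\section{Introduction}

A \emph{linear forest} is a graph whose components are paths. The \emph{linear arboricity} $\la(G)$ of a graph $G$ is the least number of linear forests into which $E(G)$ can be partitioned. All graphs here are finite and simple, and edge-colorings need not be proper unless we say so.

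The \emph{Linear Arboricity Conjecture}, posed by Akiyama, Exoo and Harary~\cite{AEH} in 1980, states that $\la(G)\le\lceil(\Delta+1)/2\rceil$ for every graph $G$ of maximum degree $\Delta$. A linear forest has at most two edges at each vertex, so $\la(G)\ge\lceil\Delta/2\rceil$. The strongest case of the conjecture is that of odd $\Delta$. There the two bounds agree, and the statement for an odd $\Delta$ implies the statement for $\Delta-1$.

Alon~\cite{Alon} showed that $\la(G)\le\Delta/2+o(\Delta)$. After improvements in~\cite{AS,FFJ}, the error term was lowered to $O(\sqrt\Delta\log^4\Delta)$ by Lang and Postle~\cite{LP}. Christoph, Dragani\'c, Gir\~ao, Hurley, Michel and M\"uyesser~\cite{CDG} obtained the error term $O(\log n)$ for $n$-vertex graphs. The conjecture is known for binomial random graphs~\cite{DK}. For dense graphs, the exact results have needed expansion or degrees of about $n/2$ or more. Glock, K\"uhn and Osthus~\cite{GKO} settled large regular graphs of degree at least $\lfloor(n-1)/2\rfloor$. Gao and Shan~\cite{GS} settled robust expanders of linear minimum degree, and hence large graphs with $\delta(G)\ge(1+\ve)n/2$. We prove the conjecture for all large dense graphs, with no hypothesis on expansion or minimum degree, and we allow the density to be polynomially small. Sparser graphs are not covered by our argument.

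\begin{theorem}\label{main}
Let $c=10^{-8}$. If $n$ is sufficiently large, then every $n$-vertex graph $G$ with $\Delta(G)\ge n^{1-c}$ satisfies $\la(G)\le\lceil(\Delta(G)+1)/2\rceil$. In particular, $\la(G)=(\Delta(G)+1)/2$ when $\Delta(G)$ is odd.
\end{theorem}

For a $(2k-1)$-regular graph $G$, let $G^x$ be obtained by joining a new vertex $x$ to every vertex of $G$. Call a $k$-edge-coloring of $G^x$ \emph{good} if each vertex of $G$ meets each color exactly twice and every monochromatic cycle contains $x$. Deleting $x$ from a good coloring partitions $E(G)$ into $k$ linear forests.

Our plan comes from the work of Henderschedt, McDonald and Shan~\cite{HMS} on total coloring. They encode an extra constraint by giving distinct colors to edges at an auxiliary vertex. They then color the constrained edges with the help of a vertex bipartition, so that what remains is essentially a bipartite edge-coloring problem. We do this in each expanding piece of $G$, where a rainbow star at $x$ gives every color a path. Switches, colored in advance, then let these paths absorb the cycles created by the bipartite coloring.

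Several other ingredients have precedents. Adding a universal vertex to study linear arboricity appears in~\cite{GKO}, and orientations and random vertex labels are used in~\cite{Alon,AS}. Dense regular graphs are partitioned into expanders in~\cite{KLOS,GL}. K\"uhn and Osthus~\cite{KO} merge cycles by exchanging two colors on a $4$-cycle. Our systems of switches are a many-color relative of the Hamilton routers of Bowtell, Montgomery, M\"uyesser and Pokrovskiy~\cite{BMMP}.

In Section 2 we reduce Theorem~\ref{main} to regular graphs with a suitable partition. Section 3 proves a lemma that turns an approximate fractional edge-partition into an exact integral one. Section 4 applies that lemma twice to find a good coloring.

\section{Reduction}

Throughout, $n$ is sufficiently large and the constants in $O(\cdot)$ are absolute. An event holds \emph{with high probability} (whp) if it fails with probability $n^{-\omega(1)}$, so polynomially many such events can be intersected. Such assertions follow from the Chernoff--Hoeffding bounds unless another reason is given.

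Let $\partial_H(S)$ be the number of edges of $H$ with exactly one end in $S$. A graph $H$ with at least two vertices is an \emph{$a$-expander} if $\partial_H(S)\ge a\min\{|S|,|V(H)\setminus S|\}$ for all $S\subseteq V(H)$. In particular $\delta(H)\ge a$. We will deduce Theorem~\ref{main} from the next statement.

\begin{theorem}\label{reduced}
Let $\beta=n^{-10^{-6}}$, and let $G$ be a $(2k-1)$-regular graph on $n$ vertices with $k\ge20\beta n$. Suppose that $V(G)$ is partitioned into at most $1/(2\beta)$ \emph{pieces}, and each piece $P$ into two \emph{sides} $A_P,B_P$, so that:
\begin{enumerate}[(a)]
\item $|P|\ge1.9k$ and $|B_P|\ge1.1k$;
\item the bipartite graph $H_P=G[A_P,B_P]$ is a $6\beta n$-expander;
\item the edges lying in no $H_P$, called \emph{outer} edges, are oriented with $|d^+(v)-d^-(v)|\le50$ for all $v$, and the number $f(P)$ of arcs leaving $P$ minus the number entering $P$ satisfies $2k-|P|\le|f(P)|\le k$.
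\end{enumerate}
Then $G^x$ has a good coloring.
\end{theorem}

We first collect some elementary facts about expanders.

\begin{lemma}\label{exp}
Let $H$ be an $a$-expander on at most $n$ vertices.
\begin{enumerate}[(i)]
\item Deleting at most $a/4$ vertices, and then at most $a/4$ edges at each vertex, leaves an $a/2$-expander.
\item If $H'\supseteq H$ has at most $n$ vertices, $0<\delta\le n$, and each vertex outside $V(H)$ has at least $\delta$ neighbors in $V(H)$, then $H'$ is an $a\delta/(3n)$-expander.
\item If edges are kept independently, each with probability at least $p$, and $pa\ge\sqrt n$, then whp they form a $pa/2$-expander on $V(H)$.
\item If $b:V(H)\to[-a,a]$ has sum zero, then some flow with at most one unit on each edge has net outflow $b(v)$ at every $v$. If each $b(v)$ is an integer with the parity of $d_H(v)$, then $H$ has an orientation with $d^+-d^-=b$.
\end{enumerate}
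\end{lemma}

\begin{proof}
In (i), each remaining vertex loses at most $a/2$ edges. For (ii), let $S\subseteq V(H')$ and $S_0=S\cap V(H)$. By taking complements we may assume $|S_0|\le|V(H)|/2$. Then $\partial_{H'}(S)\ge a|S_0|$ and $\partial_{H'}(S)\ge\delta|S\setminus S_0|-n|S_0|$, which give $|S|\le3n\,\partial_{H'}(S)/(a\delta)$. In (iii), a set of size $m\le|V(H)|/2$ fails with probability at most $e^{-pam/8}$, and there are at most $n^m$ such sets. In (iv), we have $|\sum_{v\in S}b(v)|\le\partial_H(S)$ for all $S$, so the flow exists by the max-flow min-cut theorem. It defines a fractional orientation with outdegrees $(d_H(v)+b(v))/2$. When these are integers, the integrality of flows gives an orientation with the same outdegrees.
\end{proof}

A \emph{fractional $q$-coloring} of a set $E$ is a list of functions $y_1,\dots,y_q:E\to[0,1]$ with sum $1$. The next lemma is the rounding argument of Beck and Fiala~\cite{BF}.

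\begin{lemma}\label{round}
Let $y$ be a fractional $q$-coloring of $E$, and let $\mathcal S$ be a family of subsets of $E\times[q]$ in which each pair lies at most $r$ times. There is a $\{0,1\}$-valued fractional $q$-coloring $z$, vanishing wherever $y$ does, such that $|\sum_{(e,j)\in S}(z_j(e)-y_j(e))|\le2r$ for all $S\in\mathcal S$.
\end{lemma}

\begin{proof}
Suppose $m>0$ of the values $y_j(e)$ are not integers. They involve at most $m/2$ elements of $E$, and fewer than $m/2$ members of $\mathcal S$ contain more than $2r$ of them. We can therefore move these $m$ values along a line, preserving the sums for those elements and members, until one becomes an integer. Repeat this. The sum over a set $S$ changes only once $S$ has at most $2r$ non-integer values left.
\end{proof}

\begin{theorem}
Theorem~\ref{reduced} implies Theorem~\ref{main}.
\end{theorem}

\begin{proof}
Let $G_0$ have $N$ vertices and maximum degree $\Delta\ge N^{1-c}$. Put $k=\lceil(\Delta+1)/2\rceil$ and $d=2k-1$, so $\Delta\le d\le N$. Add edges between vertices of degree less than $d$ until those vertices form a clique $v_1,\dots,v_r$; then $r\le d$. Take two copies of this graph, and a $K_{d,d}$ decomposed into perfect matchings $M_1,\dots,M_d$. For each $i\le r$, delete $d-d(v_i)$ edges of $M_i$. Join their left ends to one copy of $v_i$ and their right ends to the other. This gives a $d$-regular graph $G\supseteq G_0$ on $n\le4N$ vertices, and it suffices to verify the hypotheses of Theorem~\ref{reduced} for $G$. With $\lambda=\beta^{-1/10}$ we have $d\ge n/\lambda$, so $k\ge20\beta n$.

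\medskip\noindent\textbf{The pieces.}
Start with the single part $V(G)$. While some part $W$ has a subset $S$ with fewer than $\lambda^{-5}|S||W\setminus S|$ edges to $W\setminus S$, split $W$ accordingly. In the end at most $\lambda^{-5}n^2/2\le\lambda^{-3}d^2/2$ edges join different parts. Call a vertex \emph{bad} if it has more than $d/100$ neighbors outside its part. At most $100\lambda^{-3}d$ vertices are bad. In each part $W$ having a vertex that is not bad, we define a \emph{core} with sides $A,B$.

If $|W|\ge2.2k$, let $(A,B)$ be a maximum cut of $G[W]$ with $|B|\ge|A|$. For each $S\subseteq W$, at least half of the edges between $S$ and $W\setminus S$ lie in this cut, as otherwise we could enlarge the cut by switching the sides of the vertices of $S$. Hence $G[A,B]$ is a $\lambda^{-5}d/4$-expander.

If $|W|<2.2k$, the core consists of the vertices of $W$ that are not bad, say $m$ of them. Each has at least $0.98d\ge6m/7$ neighbors in the core. Let $A$ be any $\lceil m/3\rceil$ of them and let $B$ be the rest. Every core vertex is then adjacent to at least $4/7$ of the opposite side. Suppose $S$ contains proportions $a$ and $b$ of the two sides, where by taking complements $a+b\le1$. Then
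\[
\partial_{G[A,B]}(S)\ge\max\{a,b\}\left(\tfrac47-\tfrac12\right)|A||B|\ge m|S|/70 .
\]
So again $G[A,B]$ is a $\lambda^{-5}d/4$-expander.

In both cases the core has at least $0.98d$ vertices and $|B|\ge1.1k$. There are thus at most $2\lambda$ cores. Every vertex outside the cores is bad, so each such vertex has at least $d/(5\lambda)$ neighbors in some side of some core. Add it to the opposite side of that core. The resulting pieces satisfy (a). By Lemma~\ref{exp}(ii), each $H_P$ is a $\lambda^{-8}n/60$-expander, which gives (b). At most $101\lambda^{-3}d^2$ edges join different pieces.

\medskip\noindent\textbf{The orientation.}
Divide the pieces into two families with as many edges between the families as possible. Each piece $P$ then sends $e_P\ge\partial_G(P)/2$ edges to the other family. Orient the outer edges fractionally as follows. An edge between the families has weight $\frac12+\frac{20}d$ in the direction from the first to the second, and every other outer edge has weight $\frac12$ in each direction. Apply Lemma~\ref{round} with $q=r=2$ to the sets of arcs leaving a vertex and the sets of arcs leaving a piece. We obtain an orientation with $|d^+(v)-d^-(v)|\le48$ and $|f(P)|=40e_P/d\pm8$. In particular $|f(P)|\le k$. If $m=2k-|P|\ge1$, then every vertex of $P$ has at least $m$ neighbors outside $P$, so $|f(P)|\ge19m-8\ge m$. This gives (c).
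\end{proof}

\section{An edge-partition lemma}

A \emph{network} is a bipartite graph with classes $V^+,V^-$ of size at most $n$, together with some \emph{stubs} and a partition of the vertices into \emph{blocks} of size at most $n$. A stub is an edge with only one end, and each vertex has at most one stub. For distinct blocks $Q,Q'$, the set of edges between $Q\cap V^+$ and $Q'\cap V^-$ is a \emph{bundle}. It is \emph{large} if it has at least $n^{0.9}$ edges.

A function $g$ on the edges defines a function on the vertices by $g(v)=\sum_{e\ni v}g(e)$. For a function $b$ on the vertices and a block $Q$, put
\[
b[Q]=\sum_{v\in Q\cap V^+}b(v)-\sum_{v\in Q\cap V^-}b(v).
\]
An edge with two ends in $Q$ contributes nothing to $g[Q]$, so only stubs and bundles matter.

In the lemma below, each vertex is declared \emph{open} or \emph{closed} for each $j\in[q]$. An edge is open for $j$ if all its ends are, and closed otherwise. We are also given positive integers $s_1,\dots,s_q$, any two of which differ by at most one. We put $\delta_j(v)=s_j$ if $v$ is open for $j$, and $\delta_j(v)=0$ otherwise.

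\begin{lemma}\label{split}
Let $n^{-1/1000}\le\gamma\le1/\log n$, let $\ve=\gamma^2$, and let $q\le n^{1/100}$. Let $\cN$ be a network with at most $1/\gamma$ blocks, and let $y$ be a fractional $q$-coloring of its edges with $y_j(e)=0$ whenever $e$ is closed for $j$. Assume the following.
\begin{enumerate}[(N1)]
\item Each vertex $v$ has degree $\sum_j\delta_j(v)$, and for each block $Q$ the number $\delta_j[Q]/s_j$ does not depend on $j$. At most $\ve n$ vertices are closed for any one index, and each vertex is closed for at most $\ve q$ indices.
\item Each block $Q$ has at least $\gamma n$ stubs and is the vertex set of a $\gamma n$-expander $F_Q\subseteq\cN$. The stubs and the edges of the graphs $F_Q$ are called \emph{free}.
\item $y_j(v)=\delta_j(v)\pm\ve n/q$ for all $v$ and $j$. If $e$ is free and open for $j$, then $y_j(e)\ge1/(2q)$, and if it is a stub then $y_j(e)=(1\pm\ve)/q$.
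\item For every large bundle $E$ and all distinct $i,j$,
\[
\sum_{e\in E}y_j(e)=(1\pm\ve)\frac{|E|}q\qquad\text{and}\qquad\sum_{e\in E}y_i(e)y_j(e)\ge\frac{|E|}{2q^2}.
\]
\end{enumerate}
Then the edges can be partitioned into $\cN_1,\dots,\cN_q$ so that each $v$ has degree $\delta_j(v)$ in $\cN_j$, and $y_j>0$ on $\cN_j$. We may also require that:
\begin{enumerate}[(a)]
\item each $\cN_j$ has at least $\gamma n/(20q)$ stubs in every block;
\item for given $a$-expanders $T_{j,Q}\subseteq F_Q$ whose edges are open for $j$, where $a\ge n^{0.9}$, each $T_{j,Q}\cap\cN_j$ is an $a/(16q)$-expander on $V(T_{j,Q})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Degrees will be corrected by means of the following claim.

\begin{claim}\label{flow}
Let $W$ be a set of vertices and $a\ge1$. Suppose that for each block $Q$ we have an $a$-expander in $\cN$ with vertex set $W\cap Q$, and at least $a$ stubs in $W\cap Q$. If $b$ vanishes outside $W$, and $|b(v)|,|b[Q]|\le M$ for all $v,Q$, then some function $g$ supported on these expanders and stubs satisfies $g(v)=b(v)$ for all $v$ and $|g(e)|\le2M/a$ for all $e$.
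\end{claim}

\begin{proofc}
Spread $b[Q]$ evenly over the given stubs of $Q$, changing the sign for stubs in $V^-$. The remaining demand $b'$ has $b'[Q]=0$ and $|b'(v)|\le2M$. After scaling, Lemma~\ref{exp}(iv) gives a flow with net outflow $b'$ on $V^+$ and $-b'$ on $V^-$. Let $g(e)$ be the flow along $e$ from $V^+$ to $V^-$.
\end{proofc}

\begin{claim}\label{exact}
We may modify $y$, without enlarging its support, so that $y_j(v)=\delta_j(v)$ for all $v,j$, and $y_j(e)\ge1/(4q)$ for every free edge $e$ open for $j$.
\end{claim}

\begin{proofc}
Put $w_j=s_j/\sum_is_i$. By (N1) and (N2) we have $\gamma n\le\sum_is_i=O(n)$, so $w_j=(1\pm\ve)/q$ and $s_j=O(n/q)$.

We first treat each large bundle $E$. Write $\sum_{e\in E}y_j(e)=(1+\ve_j)w_j|E|$, so that $\ve_j=O(\ve)$ and $\sum_jw_j\ve_j=0$. Let $c_{jj}=0$, and for $i\ne j$ let
\[
c_{ji}=\frac{(\ve_i-\ve_j)w_iw_j|E|}{\sum_{e\in E}y_i(e)y_j(e)}=O(\ve).
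\]
For $e\in E$, replace $y_j(e)$ by $y_j(e)\bigl(1+\sum_ic_{ji}y_i(e)\bigr)$. Since $c_{ij}=-c_{ji}$, this is still a fractional coloring, and now $\sum_{e\in E}y_j(e)=w_j|E|$.

Let $b_j(v)=\delta_j(v)-y_j(v)$, and let $M$ be the maximum of all $|b_j(v)|$ and $|b_j[Q]|$. We have $b_j(v)=O(\ve n/q)$ by (N3). By (N1), $b_j[Q]$ is the signed sum of $w_j-y_j(e)$ over the bundles and stubs at $Q$. Large bundles contribute zero, the other bundles contribute at most $2n^{0.9}/\gamma$, and the stubs contribute $O(\ve n/q)$. Thus $M=O(\ve n/q)$.

We now show how to halve $M$. By Lemma~\ref{exp}(i) and Claim~\ref{flow}, there are functions $g_j$, supported on the free edges open for $j$, with $g_j(v)=b_j(v)$ and $|g_j(e)|\le\mu:=4M/(\gamma n)$. Their sum $g$ has $|g(e)|\le q\mu$, and $g(v)=0$ for all $v$ because $\sum_jb_j=0$. Let $q(e)\ge(1-2\ve)q$ be the number of indices for which $e$ is open. For each such index $j$, add $g_j(e)-g(e)/q(e)$ to $y_j(e)$. This preserves $\sum_jy_j(e)$. The new error at $v$ is $h_j(v)$, where
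\[
h_j(e)=g(e)\left(\frac{\mathbf 1[e\text{ is open for }j]}{q(e)}-\frac1q\right).
\]
The function $h_j$ is supported on free edges. Its absolute value is $O(\ve\mu)$ on open edges and at most $\mu$ on closed ones. A closed vertex has no error, an open vertex meets at most $\ve n$ closed edges, and at most $\ve n$ stubs are closed. Hence the new value of $M$ is $O(\ve\mu n)=O(\gamma M)$, which is at most $M/2$.

Iterate and pass to the limit. Each $y_j(e)$ with $e$ free changes by $O(\gamma/q)$ in total, and the other values do not change during the iteration. The claim follows.
\end{proofc}

It remains to round $y$. For the edges that are not free, apply Lemma~\ref{round} with $r=3$ to the sets $E\times\{j\}$, where $E$ is a bundle or the set of these edges at a vertex. This changes each $y_j(v)$ by at most $6$ and each $y_j[Q]$ by at most $12/\gamma$.

Let $\eta=1/(8q)$. We treat the free edges independently at random. List the indices for which a free edge $e$ is open in increasing order. Each pair of consecutive indices in the list is selected with probability $\eta$, these events being mutually exclusive. If a pair is selected, then $e$ is \emph{shared} by that pair and has weight $\frac12$ in each of its two indices. Otherwise $e$ is given outright to one index of the list, with probabilities chosen so that its expected weight in each $j$ is $y_j(e)$. The probability that $e$ is given outright to $j$ is then at least $y_j(e)-\eta\ge\eta$. Whp the resulting fractional coloring $z$ satisfies
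\begin{equation}\label{noise}
z_j(v)=\delta_j(v)\pm n^{2/3}\quad\text{and}\quad z_j[Q]=\delta_j[Q]\pm n^{2/3}.
\end{equation}
Whp the edges given outright also provide (a) and, by Lemma~\ref{exp}(iii), provide (b). They will not be moved again.

For $j<q$, let $W_j$ be the set of vertices open for $j$ and for some larger index, and let $E_j$ be the set of edges shared by $j$ and a larger index. At most $2\ve n$ vertices lie outside $W_j$. At each vertex of $W_j$, all but $2\ve n$ edges are open for $j$ and for a larger index. By Lemma~\ref{exp}(i) and (iii), whp $E_j$ contains an $\eta\gamma n/4$-expander on each $W_j\cap Q$, as well as $\eta\gamma n/4$ stubs there. Say that an edge \emph{jumps} $j$ if it is shared by indices $i<j<i'$. Such an edge is closed for $j$. So whp at most $2\eta\ve n$ stubs jump $j$, and at most $2\eta\ve n$ edges at any vertex of $W_j$ jump $j$. Fix an outcome with all these properties.

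For $j=1,\dots,q-1$ in turn, we give each edge of $E_j$ to one of its two indices so that the degrees in $j$ become exact. Suppose this has been done for all smaller indices, and let $z'$ be the current coloring. The error in $j$ is
\[
b(v)=\delta_j(v)-z'_j(v)=\sum_{i\le j}\bigl(\delta_i(v)-z'_i(v)\bigr).
\]
It vanishes outside $W_j$: a vertex closed for $j$ has no weight in $j$, and a vertex closed for all larger indices has all its weight in $1,\dots,j$. Also $\sum_{i\le j}z'_i(e)=\sum_{i\le j}z_i(e)$ unless $e$ jumps $j$. By~\eqref{noise}, all $|b(v)|$ and $|b[Q]|$ are therefore at most $qn^{2/3}+\eta\ve n\le2\eta\ve n$.

By Claim~\ref{flow}, the error can be removed by changing the weights $z'_j(e)=\frac12$ on $E_j$ by at most $16\gamma<\frac12$. Outside $E_j$, the function $z'_j$ is already integral. The incidence matrix of a bipartite graph with stubs is totally unimodular, so the error can also be removed using weights in $\{0,1\}$ on $E_j$. Give the edges of weight $1$ to $j$, and give each other edge of $E_j$ to its larger index. After step $q-1$, the degrees in $q$ are exact as well, by (N1).
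\end{proof}

\section{Proof of Theorem 2}

We use three standard results.

\begin{theorem}[K\"onig~\cite{Konig}]\label{konig}
A bipartite graph of maximum degree $s$ has a proper $s$-edge-coloring.
\end{theorem}

\begin{theorem}[Cheeger's inequality; see~\cite{Chung}]\label{cheeger}
Let $H$ have no isolated vertices, and suppose that $\partial_H(S)\ge\phi\min\{\sum_{v\in S}d(v),\sum_{v\notin S}d(v)\}$ for all $S$. Then the matrix with entries $\mathbf 1[uv\in E(H)]/\sqrt{d(u)d(v)}$ has second largest eigenvalue at most $1-\phi^2/2$.
\end{theorem}

\begin{theorem}[McDiarmid~\cite{McD}]\label{mcd}
If $X$ is a function of independent variables, and changing the $i$th variable changes $X$ by at most $c_i$, then $\Pr(|X-\mathbb EX|\ge u)\le2\exp(-2u^2/\sum_ic_i^2)$.
\end{theorem}

Theorem~\ref{mcd} will be used as follows. Given at most $\beta^{-2}$ sets of edges of $G$, each of size at least $n^{0.9}$, call a vertex \emph{heavy} if it meets at least $n^{-0.1}|E|$ edges of one of these sets $E$. Otherwise call it \emph{light}. At most $n^{0.11}$ vertices are heavy. The squares of the $E$-degrees of the light vertices sum to at most $2n^{-0.1}|E|^2$, so:
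\begin{enumerate}
\item[($*$)] If the light vertices make independent random choices, then whp the number of edges of $E$ with a property determined by the choices at their ends is within $n^{-0.04}|E|$ of its mean.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{reduced}]
Put
\[
\zeta=\beta^9,\qquad\sigma=\beta^{48},\qquad t_0=\beta^{70}n,\qquad t=\lfloor(1-\beta^7)t_0\rfloor,\qquad q=\lceil\beta^{-80}\rceil .
\]
Divide the $k$ colors into $q$ \emph{groups} whose sizes $s_1,\dots,s_q$ differ by at most one. Then $s_j\le\beta^{10}t_0$.

In the construction phase we build, for each color and each piece, a family of paths connected by switches, one of which starts at $x$. The colors of a group use the same vertices for this. We then orient $G^x$. In the coloring phase we color the remaining edges so that every monochromatic cycle of $G$ contains one of these paths, and we use the switches to remove the cycles.

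\bigskip\noindent\underline{\textsc{Construction Phase.}}

\medskip\noindent\textbf{Step 1: Choosing the slices.}

For $v\in P$ let $p_v=t_0d_{H_P}(v)/e(H_P)$. These numbers sum to $t_0$ on each side, and (b) gives $\beta^{71}\le p_v\le\beta^{68}$. For each group $j$ and each side, we form $\lfloor\beta^{-19}\rfloor$ disjoint subsets of that side, called \emph{samples}. A vertex $v$ joins at most one of them, and it joins each with probability $p_v$. Each vertex of each $B_P$ also takes a uniform \emph{label} in $[q]$. Finally, each edge of each $H_P$ is placed uniformly in one of three graphs $H^0_P,H^1_P,H^2_P$. All these choices are independent.

Define heavy vertices using the sets $E$ of all outer arcs from one side to another side (or to the same side) that have $|E|\ge n^{0.9}$. Let $Z_j$ be the set of light vertices that have label $j$ or lie in a sample of group $j$. Then $\Pr(v\in Z_j)\le2\beta^{49}$. Whp the following hold.
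\begin{enumerate}[(S1)]
\item $|Z_j|\le\sigma n$, and each vertex lies in at most $\sigma q$ of the sets $Z_j$. A sample of group $j$ has $t_0\pm n^{2/3}$ vertices, of which at most $\sigma t_0$ lie in $Z_i$ for any given $i\ne j$. At most $\sigma|E|$ arcs of each set $E$ above meet $Z_j$.
\item At least $s_j$ light vertices of each $B_P$ have label $j$.
\item Each $H^i_P$ is a $\beta n$-expander, and the degrees of a vertex in $H^1_P$ and $H^2_P$ differ by at most $n^{2/3}$. In each $H^i_P$, every vertex has at least $\beta^2t_0$ neighbors in every sample of the opposite side.
\item For each $u\in B_P$, every sample in $B_P$ has at least $\beta^4t_0$ vertices $u'$ such that $u$ and $u'$ have at least $\beta^4t_0$ common $H^0_P$-neighbors in every sample in $A_P$.
\end{enumerate}
The last assertion of (S1) uses ($*$), and (S2) uses $|B_P|\ge1.1k$. For (S4), fix $H^0_P$ first. At least $\beta n(\beta n-1)$ paths of length two start at $u$, so at least $\beta^2n/3$ other vertices have $\beta^2n/2$ or more common neighbors with $u$. Now use $p_v\ge\beta^{71}$.

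We also need the samples to inherit expansion; compare~\cite{FHMV} for sparse pseudorandom graphs.

\begin{claim}\label{sample}
Whp, for all samples $U\subseteq A_P$ and $U'\subseteq B_P$, each $H^i_P[U,U']$ is a $\beta^4t_0/48$-expander. Moreover, $H^0_P$ has at least $\beta^8t_0^2$ edges between any $X\subseteq U$ and $Y\subseteq U'$ with $|X|,|Y|\ge\beta^3t_0$ and $|X|+|Y|\ge(1-\beta^6)t_0$.
\end{claim}

\begin{proofc}
Write $H=H_P$, and let $M$ be the $A_P\times B_P$ matrix with entries $\mathbf 1[uv\in E(H)]/\sqrt{d_H(u)d_H(v)}$. By Theorem~\ref{cheeger}, its second singular value is at most $1-\beta^2/2$. Let $C$ and $D$ be the diagonal matrices with entries $\mathbf 1[u\in U]/\sqrt{p_u}$ and $\mathbf 1[v\in U']/\sqrt{p_v}$, and put $W=CMD$. Then $W$ gives each edge $uv$ of $H[U,U']$ the weight
\[
\frac{e(H)}{t_0d_H(u)d_H(v)}\le\frac1{\beta^2t_0}.
\]
Given that a vertex is sampled, its weighted degree has mean $1$, and whp it is $1\pm n^{-0.3}$.

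Each entry of $M^TC^2M-M^TM$ and of $MD^2M^T-MM^T$ is a sum of at most $n$ independent terms of mean zero and absolute value at most $\beta^{-73}n^{-2}$. Whp all these entries have absolute value at most $n^{-1.4}$, so both matrices have operator norm at most $n^{-0.4}$. Hence $W^TW$ is within $\beta^{-71}n^{-0.4}$ of $DM^TMD$ in norm, and the latter matrix has the same nonzero eigenvalues as $MD^2M^T$. By Weyl's inequality, the second singular value of $W$ is at most $1-\beta^2/3$. The Laplacian of the weighted graph on $U\cup U'$ therefore has second smallest eigenvalue at least $\beta^2/4$. So every cut has weight at least $\beta^2/8$ times the size of its smaller part. In particular, $H[U,U']$ is a $\beta^4t_0/8$-expander.

Let $w(\cdot,\cdot)$ denote the total weight between two sets. The cut defined by $X\cup(U'\setminus Y)$, and the weighted degrees of $X$ and $U'\setminus Y$, give
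\begin{align*}
w(X,Y)+w(U\setminus X,U'\setminus Y)&\ge\beta^5t_0/8,\\
w(X,Y)-w(U\setminus X,U'\setminus Y)&\ge-\beta^6t_0-O(n^{0.7}).
\end{align*}
Thus $w(X,Y)\ge\beta^5t_0/20$, and $H$ has at least $\beta^7t_0^2/20$ edges between $X$ and $Y$. We pass to the graphs $H^i_P$ by Lemma~\ref{exp}(iii) and a union bound over the at most $4^n$ pairs $X,Y$.
\end{proofc}

Fix an outcome satisfying (S1)--(S4) and Claim~\ref{sample}. For each $j$ and $P$, choose $s_j$ light vertices of $B_P$ with label $j$, and assign one to each color of group $j$ as its \emph{root} in $P$. The $k$ roots in a piece are distinct. From each sample of group $j$, take a set of $t$ light vertices that are not roots of group $j$, and call it a \emph{slice}. For each $j$ and $P$, choose one slice $U^*\subseteq B_P$ and replace $s_j$ of its vertices by the roots of group $j$. Every slice of group $j$ lies in $Z_j$ and omits at most $2\beta^7t_0$ vertices of its sample.

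\medskip\noindent\textbf{Step 2: Building strands and switches.}

Fix a group $j$ and a piece $P$, and consider only their slices. We will color edges between slices so that each color has degree at most two at each vertex. At any moment, call an edge of $H^0_P$ \emph{available} if it is uncolored and is not contained in any $Z_i$ with $i\ne j$. We use only available edges, so different groups never compete for an edge. By (S1), the number of unavailable edges of $H^0_P$ from a vertex to a slice is always at most
\[
\sigma^2qt_0+3s_j\le\zeta t .
\]
Let $\ell=\lceil2/\zeta\rceil+2$.

\begin{claim}\label{link}
At any moment the following hold.
\begin{enumerate}[(1)]
\item If equally many vertices, at most $\zeta t/2$, are deleted from each of two slices on opposite sides, then the remaining vertices have an available perfect matching.
\item Take a sequence of more than $\ell$ distinct slices on alternating sides, and forbid at most $\zeta t/2$ vertices in each interior slice. Any vertex of the first slice is joined to any vertex of the last by an available path that visits the slices once each, in order, and avoids the forbidden vertices.
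\end{enumerate}
\end{claim}

\begin{proofc}
Let $U,U'$ be slices on opposite sides. We show that each nonempty $X\subseteq U$ has at least $\min\{t,|X|+\zeta t\}$ available neighbors in $U'$. Otherwise the set $Y$ of the other vertices of $U'$ is nonempty, and $|X|+|Y|>t-\zeta t$. By (S3), both $X$ and $Y$ have size at most $t-\beta^2t_0/2$, so both have size at least $\beta^2t_0/3$. After discarding roots, Claim~\ref{sample} gives $\beta^8t_0^2>\zeta t^2$ edges of $H^0_P$ between them. One of these is available, a contradiction.

Now (1) follows from Hall's theorem. In (2), the number of reachable unforbidden vertices grows by at least $\zeta t/2$ from each slice to the next until it reaches $t-\zeta t/2$, and it then stays at least that large. A set of that size has the whole of the next slice as its neighborhood.
\end{proofc}

Set aside slices $I_A,O_A,U^\circ\subseteq A_P$ and $I_B,O_B\subseteq B_P$, all different from $U^*$. Split a Hamilton path of $K_{t,t}$ into $h\le22/\zeta$ matchings, each of size at most $\zeta t/10$. From the other slices, form $3h$ disjoint \emph{stages}, each having $2\ell$ slices on each side. There are enough slices, since $3+6h\ell\le\beta^{-19}$.

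Each color of the group will arrange these slices into two \emph{tracks} on alternating sides:
\[
I_A,\ U^*,\ (\text{stages}),\ O_A\qquad\text{and}\qquad I_B,\ (\text{stages}),\ U^\circ,\ O_B .
\]
The stages are taken in order. Each contributes to each track a sequence of $2\ell$ slices starting in $A_P$, and the arrangement within a stage may depend on the color. The color will receive a perfect matching between every two consecutive slices of a track, with one exception. We delete one vertex from $I_A$, the same for all colors. A color with root $r$ receives the edge $xr$ and a perfect matching between $I_A$ and $U^*\setminus\{r\}$, using Claim~\ref{link}(1). Each color thus gets $2t$ disjoint paths from $I_A\cup I_B\cup\{x\}$ to $O_A\cup O_B$, which we call its \emph{strands}. Identify their starting vertices with the vertices of $K_{t,t}$, one class for each track.

A \emph{switch owned by} a color $\alpha$ is a copy of $K_{2,3}$ with classes $\{u_2,u_4\}$ and $\{u_1,u_3,u_5\}$, in which $u_2u_5$ and $u_4u_1$ have color $\alpha$, and the path $u_1u_2u_3u_4u_5$ has another color $\alpha'$. To \emph{flip} the switch is to exchange the two colors on the cycle $u_1u_2u_5u_4$. After a flip, $\alpha$ has the edges $u_1u_2$ and $u_4u_5$, while $\alpha'$ has the path $u_1u_4u_3u_2u_5$. This path has the same ends and the same vertices as the old one.

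Divide the group into teams of two or three colors. We build the strands of one team at a time, stage by stage. Devote a different stage to each pair consisting of a color $\alpha$ of the team and one of the $h$ matchings $J$. In that stage, choose another color $\alpha'$ of the team, and slices $U_1,U_3,U_5\subseteq A_P$ and $U_2,U_4\subseteq B_P$. By (S4), we can greedily find $|J|$ disjoint available copies of $K_{2,3}$ with $u_i\in U_i$, since
\[
\beta^4t_0>2\beta^7t_0+2\zeta t+|J|.
\]
Color them with $\alpha$ and $\alpha'$ as switches owned by $\alpha$, and assign one to each edge of $J$.

For $\alpha$, let the first track end this stage with $U_5,U_2$, and the second with $U_1,U_4$. For each edge of $J$ in turn, use Claim~\ref{link}(2) to extend the two corresponding strands to the vertices $u_5$ and $u_1$ of its switch, avoiding the earlier extensions. For $\alpha'$, let the first track begin this stage with $U_1,\dots,U_5$. In every color, the edges prescribed between two consecutive slices now form a matching of size at most $\zeta t/10$. Complete it to a perfect matching by Claim~\ref{link}(1). All remaining arrangements are arbitrary, and all remaining perfect matchings come from Claim~\ref{link}(1).

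We do this for every $j$ and $P$. All switches are edge-disjoint, and the following holds.
\begin{enumerate}
\item[(R)] For each color $\alpha$ and piece $P$, join two strands of $\alpha$ in $P$ if they contain the two $\alpha$-edges of a switch owned by $\alpha$. The resulting graph is connected, and one of these strands contains $x$.
\end{enumerate}

\noindent\textbf{Step 3: Orienting $G^x$.}

Keep the given orientation of the outer edges. In each piece, direct $H^1_P$ from $A_P$ to $B_P$ and $H^2_P$ from $B_P$ to $A_P$. If $f(P)\ge0$, direct the strands in $P$ as they were built. If $f(P)<0$, direct them backwards and exchange the names $I$ and $O$. In either case, strands start in $I_A\cup I_B\cup\{x\}$ and end in $O_A\cup O_B\cup\{x\}$.

Since $G$ is regular of odd degree, $f(P)\equiv|P|\pmod2$. We direct $(|P|+f(P))/2$ of the edges between $x$ and $P$ towards $P$, and the rest towards $x$. This is consistent with the $k$ root edges, because their direction is to be used $(|P|+|f(P)|)/2\ge k$ times, by (c). The other direction is to be used at least $0.45k$ times. Each side has at least $\lceil\beta n\rceil$ vertices that are not roots, and we use the other direction at $\lceil\beta n\rceil$ or more vertices of each side.

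For the edges oriented so far, $d^+-d^-$ sums to zero over each piece. By (c), (S1) and (S3), it is $O(\sigma n)$ at each vertex of $G$. The unoriented edges in $P$ are the uncolored edges of $H^0_P$. Only $O(\sigma n)$ edges at a vertex of $G$ are colored, so these edges form a $\beta n/2$-expander. All degrees of vertices of $G$ in $G^x$ are even, so the parity condition of Lemma~\ref{exp}(iv) holds. That lemma completes the orientation so that every vertex of $G$ has indegree and outdegree $k$.

\bigskip\noindent\underline{\textsc{Coloring Phase.}}

\medskip\noindent\textbf{Step 1: Dividing the uncolored edges among the groups.}

Form a network $\cN$ with vertices $v^+$ and $v^-$ for each $v\in V(G)$. An uncolored arc $uv$ of $G$ becomes the edge $u^+v^-$. An uncolored arc $vx$ or $xv$ becomes a stub at $v^+$ or $v^-$, respectively. The blocks are the sets $A_P^+\cup B_P^-$ and $B_P^+\cup A_P^-$, and their expanders $F_Q$ are $H^1_P$ and $H^2_P$. The large bundles are exactly the sets $E$ of outer arcs in (S1).

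Declare $v^+$ closed for $j$ if a strand of group $j$ has an arc leaving $v$. Declare $v^-$ closed for $j$ if such a strand has an arc entering $v$. In either case every color of the group has exactly one such arc. Hence the degrees in $\cN$ are as required in (N1). The strand arcs of one color of group $j$ match up the closed vertices within each block, except for one vertex in each piece that is covered by a root edge. That vertex lies in $B_P^-$ if $f(P)\ge0$ and in $B_P^+$ otherwise, whatever $j$ is. So $\delta_j[Q]/s_j$ does not depend on $j$.

Take $\gamma=\beta$. The rest of (N1) follows from (S1), and (N2) follows from (S3) and the orientation at $x$. Spread each edge uniformly over the indices for which it is open. By (S1), every nonzero $y_j(e)$ is $(1+O(\sigma))/q$. A vertex open for $j$ meets $k-O(\sigma n)$ edges open for $j$, and at most $\sigma|E|$ edges of a large bundle $E$ are closed for $j$. Since $\sigma=o(\beta^2)$, conditions (N3) and (N4) hold.

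For $Q=A_P^+\cup B_P^-$, let $T_{j,Q}$ have as its vertices those of $Q$ that are open for $j$. Its edges are the arcs of $H^1_P$ between them with tail in $O_A$ or head in $I_B$, these being the slices of group $j$ in $P$. It contains $H^1_P[O_A,I_B]$, which is a $\beta^5t_0$-expander by Claim~\ref{sample} and Lemma~\ref{exp}(i). By (S3), every other vertex has at least $\beta^2t_0/2$ neighbors in that subgraph. Thus $T_{j,Q}$ is a $\beta^{148}n$-expander by Lemma~\ref{exp}(ii). For the other block of $P$, use $H^2_P$, $O_B$ and $I_A$ in the same way.

Lemma~\ref{split} now partitions $\cN$ into networks $\cN_j$, where $\cN_j$ is $s_j$-regular on the vertices open for $j$. We discard its other vertices. Each block of $\cN_j$ has at least $\beta^{230}n$ stubs and is spanned by the $\beta^{230}n$-expander $T_{j,Q}\cap\cN_j$.

\medskip\noindent\textbf{Step 2: Excluding cycles that avoid the strands.}

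Fix $j$. Call a vertex of $G$ \emph{ordinary} if it lies on no strand of group $j$; its two copies in $\cN_j$ are then also called ordinary. Call an arc of $G$ ordinary if both its ends are.

\begin{claim}\label{acyclic}
The network $\cN_j$ can be partitioned into spanning regular networks, in each of which the ordinary arcs contain no directed cycle of $G$.
\end{claim}

\begin{proofc}
Put $\gamma=\beta^{230}$, $L=\lceil\gamma^{-4}\rceil$ and $q'=L^4\le n^{1/100}$. We apply Lemma~\ref{split} with $q'$ indices, no closed vertices, and nearly equal degrees summing to $s_j$. Take $F_Q=T_{j,Q}\cap\cN_j$, and note that it has no ordinary arcs. Conditions (N1) and (N2) hold.

Redefine heavy vertices using the large bundles of $\cN_j$. Independently for each $i\in[q']$ and each ordinary $v\in V(G)$, choose a \emph{height} $h_i(v)$. It is uniform in $[L]$ if $v$ is light, and uniform in $\{2,\dots,L-1\}$ if $v$ is heavy. An ordinary arc $uv$ is \emph{allowed} in $i$ if $h_i(v)=h_i(u)+1$. This has probability $(1+O(1/L))/L$, so whp each ordinary arc is allowed in $(1+O(1/L))L^3$ indices. Spread it uniformly over those indices. Each of its nonzero weights is then $(1+O(1/L))L/q'$.

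For an ordinary vertex $w$ of $\cN_j$, let $\rho_i(w)$ be the sum of $1/q'-y_i(e)$ over the ordinary arcs $e$ at $w$. Then $\sum_i\rho_i(w)=0$. To each edge $e$ of $F_Q$ at $w$, give the weights
\[
y_i(e)=\frac1{q'}+\frac{\rho_i(w)}{d_{F_Q}(w)}.
\]
This is unambiguous, since $e$ has only one ordinary end. Give every remaining edge weight $1/q'$ in each index. The weights of each edge now sum to $1$, and $y_i(w)=s_j/q'$ for every ordinary $w$.

Call $v^+$ \emph{extreme} in $i$ if $h_i(v)=L$, and call $v^-$ extreme in $i$ if $h_i(v)=1$. Whp at most $4n/L$ vertices are extreme in $i$. No ordinary arc at an extreme vertex $w$ is allowed, so $0\le\rho_i(w)\le n/q'$. If $w$ is ordinary but not extreme and meets $m$ ordinary arcs, then whp $m/L\pm n^{2/3}$ of them are allowed, so $\rho_i(w)=O(n/(Lq'))$. Since $d_{F_Q}(w)\ge\gamma n$, all weights on free edges are at least $1/(2q')$. At a vertex that is not ordinary, the weighted degree differs from $s_j/q'$ by at most
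\[
\sum_w\frac{|\rho_i(w)|}{\gamma n}=O\left(\frac n{\gamma Lq'}\right)=O\left(\frac{\gamma^3n}{q'}\right).
\]
This proves (N3).

For (N4), let $E$ be a large bundle with $m$ ordinary arcs. Its other arcs have all weights equal to $1/q'$. Condition on the heights of the heavy vertices. At most $n^{0.22}$ arcs have two heavy ends. Every other ordinary arc is allowed with probability $(1+O(1/L))/L$, independently for different indices. By ($*$), whp the numbers of arcs of $E$ allowed in one given index, and in two given indices, are
\[
(1+O(1/L))\frac mL\pm2n^{-0.04}|E|\qquad\text{and}\qquad(1+O(1/L))\frac m{L^2}\pm2n^{-0.04}|E|.
\]
As $L^3\le n^{0.01}$, this gives (N4).

Lemma~\ref{split} yields a partition into regular networks. Every ordinary arc in the $i$th network increases $h_i$, so these arcs contain no directed cycle.
\end{proofc}

\noindent\textbf{Step 3: Applying K\"onig's Theorem.}

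Distribute the colors of group $j$ among the networks of Claim~\ref{acyclic}, giving each network as many colors as its degree. Give each stub a new second end of its own, and color each network properly by Theorem~\ref{konig}. Each vertex open for $j$ then meets each color of group $j$ once. Doing this for all $j$ and including the strands, we obtain a $k$-edge-coloring of $G^x$ in which each vertex of $G$ has one entering arc and one leaving arc of each color.

In $G$, each color class is thus a disjoint union of paths and cycles, and its cycles are directed. By Claim~\ref{acyclic}, a cycle whose color $\alpha$ is in group $j$ has a vertex that is not ordinary for $j$. All colors of the group cover the same vertices with their strands, so this vertex lies on a strand of $\alpha$. The cycle contains that strand.

\medskip\noindent\textbf{Step 4: Flipping switches to get a good coloring.}

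We now forget the orientation. For a color $\alpha$, form a graph whose nodes are the components of color $\alpha$ in $G$. Join two nodes if they contain the two $\alpha$-edges of a switch owned by $\alpha$. A strand containing $x$ lies, after $x$ is deleted, in a path component. So by (R) and Step 3, every cycle node can be reached from a path node. Choose a spanning forest of this graph with exactly one path node in each tree.

Flip the switches of this forest in order of their distance from the path nodes. When a switch is flipped, one of its $\alpha$-edges lies on a path, and the other lies on a cycle that has not yet been touched. The flip replaces that path and that cycle by a single path on the same vertices. In the end, color $\alpha$ has no cycle in $G$.

In any other color, each of these flips at most replaces a path of length four by one with the same ends and vertices. This changes neither the vertex sets of the components of that color nor which of them are cycles. It also leaves all other switches intact, since switches are edge-disjoint. We may therefore treat the colors one after another. Flips preserve the degree of every vertex in every color, so the final coloring of $G^x$ is good.
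\end{proof}

\begin{thebibliography}{99}

\bibitem{AEH} J.~Akiyama, G.~Exoo, and F.~Harary. Covering and packing in graphs III: Cyclic and acyclic invariants. \emph{Math. Slovaca}, 30:405--417, 1980.

\bibitem{Alon} N.~Alon. The linear arboricity of graphs. \emph{Israel J. Math.}, 62:311--325, 1988.

\bibitem{AS} N.~Alon and J.~H. Spencer. \emph{The Probabilistic Method}. Wiley, fourth edition, 2016.

\bibitem{BF} J.~Beck and T.~Fiala. ``Integer-making'' theorems. \emph{Discrete Appl. Math.}, 3:1--8, 1981.

\bibitem{BMMP} C.~Bowtell, R.~Montgomery, A.~M\"uyesser, and A.~Pokrovskiy. A proof of Andersen's rainbow path conjecture for large $n$. arXiv:2608.06369, 2026.

\bibitem{CDG} M.~Christoph, N.~Dragani\'c, A.~Gir\~ao, E.~Hurley, L.~Michel, and A.~M\"uyesser. New bounds for linear arboricity and related problems. arXiv:2507.20500, 2025.

\bibitem{Chung} F.~R.~K. Chung. \emph{Spectral Graph Theory}. American Mathematical Society, 1997.

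\bibitem{DK} N.~Dragani\'c and M.~Krivelevich. Efficient Hamilton covers and linear arboricity of random graphs. arXiv:2607.14881, 2026.

\bibitem{FFJ} A.~Ferber, J.~Fox, and V.~Jain. Towards the linear arboricity conjecture. \emph{J. Combin. Theory Ser. B}, 142:56--79, 2020.

\bibitem{FHMV} A.~Ferber, J.~Han, D.~Mao, and R.~Vershynin. Hamiltonicity of sparse pseudorandom graphs. arXiv:2402.06177, 2024.

\bibitem{GS} Y.~Gao and S.~Shan. Linear arboricity of robust expanders. arXiv:2405.18494.

\bibitem{GKO} S.~Glock, D.~K\"uhn, and D.~Osthus. Optimal path and cycle decompositions of dense quasirandom graphs. \emph{J. Combin. Theory Ser. B}, 118:88--108, 2016.

\bibitem{GL} V.~Gruslys and S.~Letzter. Cycle partitions of regular graphs. \emph{Combin. Probab. Comput.}, 30:526--549, 2021.

\bibitem{HMS} O.~Henderschedt, J.~McDonald, and S.~Shan. Total coloring graphs with large minimum degree. arXiv:2507.05548, 2025.

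\bibitem{Konig} D.~K\"onig. \"Uber Graphen und ihre Anwendung auf Determinantentheorie und Mengenlehre. \emph{Math. Ann.}, 77:453--465, 1916.

\bibitem{KLOS} D.~K\"uhn, A.~Lo, D.~Osthus, and K.~Staden. The robust component structure of dense regular graphs and applications. \emph{Proc. London Math. Soc.}, 110:19--56, 2015.

\bibitem{KO} D.~K\"uhn and D.~Osthus. Hamilton decompositions of regular expanders: a proof of Kelly's conjecture for large tournaments. \emph{Adv. Math.}, 237:62--146, 2013.

\bibitem{LP} R.~Lang and L.~Postle. An improved bound for the linear arboricity conjecture. \emph{Combinatorica}, 43:547--569, 2023.

\bibitem{McD} C.~McDiarmid. On the method of bounded differences. In \emph{Surveys in Combinatorics, 1989}, pages 148--188. Cambridge University Press, 1989.

\end{thebibliography}
\end{document}
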